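\documentclass[10pt,aps,pra,onecolumn,nofootinbib]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dep}{\mathcal{D}}

\begin{document}
\title{Sub-universal circuits outperform QAOA of every depth on high-girth regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Classical circuits of two-bit stochastic gates have been proposed as a benchmark for the quantum approximate optimization algorithm (QAOA), and were observed to beat it on small Max-Cut instances. This work proves such a comparison at every degree and every depth. For each $d\ge3$ and $p\ge1$, there is a constant-depth probabilistic circuit that cuts strictly more edges in expectation than optimally tuned depth-$p$ QAOA on all $d$-regular graphs of sufficiently large girth. More generally, a classical local rule can reproduce the local statistics of QAOA on these graphs to any accuracy. Earlier comparisons at a fixed degree $d\ge3$ covered finitely many depths. The classical circuit may be much deeper than the quantum one, but its depth does not grow with the graph.
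\end{abstract}
\maketitle

\section{Introduction}

Variational quantum circuits are a leading proposal for solving optimization problems on near-term hardware, and the best studied is the quantum approximate optimization algorithm (QAOA)~\cite{fgg}. To judge it, one needs a classical competitor of a similar kind. Weitz, Pira, Ferrie and Combes~\cite{weitz} proposed the probabilistic approximate optimization algorithm (PAOA), which replaces unitary gates by two-bit stochastic matrices. In their Max-Cut experiments it beat QAOA of depth one and three on graphs with up to 20 vertices. Abdelrahman et al.~\cite{gpaoa} generalized the ansatz and reported a similar outcome for spin glasses. Both comparisons are numerical.

The standard setting for performance guarantees is Max-Cut on $d$-regular graphs of large girth, that is, without short cycles. Classical local algorithms match or beat QAOA there at depths $p=1$ and $p=2$~\cite{hastings,marwaha}. Deeper QAOA circuits then overtook the available classical guarantees~\cite{basso,fgrv,apte}, reaching a cut fraction of $0.8971$ for $d=3$ and $p=17$. Recent Monte Carlo evaluations put classical algorithms ahead again for $d=3$~\cite{morone} and for several larger degrees~\cite{senge}.

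Each of these comparisons leaves open that a deeper QAOA circuit beats every classical local algorithm. Statements about all depths are known in two limiting cases. For $d=2$, classical rules win at every $p$~\cite{ring}. For $d\to\infty$, classical local algorithms are optimal to leading order under a no-overlap-gap hypothesis~\cite{ams}, a form of which has been announced in Ref.~\cite{fullsupport}; see also Ref.~\cite{chm}. To our knowledge, no such statement was known for any fixed $d\ge3$.

In this article, we prove that for every $d\ge3$ and every $p$, a constant-depth PAOA circuit strictly outperforms depth-$p$ QAOA once the girth is large enough. The proof never evaluates QAOA. It uses two properties of the output: distant bits are independent, and the correlations across an edge have finite rank. We show that every symmetric process on the regular tree with these properties is a limit of classical local rules. This settles the approximate, finite-rank case of a question of Lyons~\cite[Question 2.2]{lyons}, who asked whether every finitely dependent process on a regular tree is a factor of independent random variables.

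The argument has two halves. One approximates the quantum output by a classical hidden Markov field whose state cannot be reconstructed from far away. The other shows that local rules can approximate every such field. The closest precedents for the latter concern the Ising model: its representation as a factor of independent variables~\cite{nsz,ising}, and its free energy on random regular graphs up to the reconstruction threshold~\cite{gpy}.

In Sec.~\ref{sec:maxcut}, we set up Max-Cut on high-girth graphs. Section~\ref{sec:qaoa} records the properties of QAOA that we need, and Sec.~\ref{sec:paoa} describes the classical circuits. We state the results in Sec.~\ref{sec:results} and prove the two halves in Secs.~\ref{sec:markov} and~\ref{sec:hidden}. Section~\ref{sec:conclusion} discusses limitations and open questions.

\section{Max-Cut on high-girth graphs}\label{sec:maxcut}

A cut of a graph $G$ assigns a bit $z_v$ to each vertex. Its \emph{cut fraction} is the fraction of edges $uv$ with $z_u\ne z_v$. Fix $d\ge3$ and put $D=d-1$. If $G$ is $d$-regular and has large girth, its neighborhoods look like those of the infinite $d$-regular tree $\mathbb T$. Algorithms with a bounded light cone can therefore be analyzed on $\mathbb T$.

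A \emph{process} is a random labeling of $\mathbb T$ whose law is invariant under all automorphisms. Labels come from a finite alphabet unless stated otherwise. They may also sit on half-edges, which we call \emph{ports}. Convergence of processes means convergence of all finite-dimensional marginals.

A process is \emph{$k$-dependent} if its restrictions to any two sets at distance greater than $k$ are independent. It is \emph{finitely dependent} if this holds for some $k$.

Deleting an edge splits $\mathbb T$ into two half-trees. A function is \emph{local} if it depends on finitely many labels. The \emph{rank} of a process is the rank of the bilinear form
\begin{equation}\label{eq:form}
\langle f,f'\rangle=\E[ff'],
\end{equation}
where $f$ is a local function on one half-tree and $f'$ is a local function on the other.

\section{Quantum Approximate Optimization Algorithm}\label{sec:qaoa}

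Depth-$p$ QAOA~\cite{fgg} starts from $|+\rangle$ on every vertex. For $j=1,\dots,p$, it applies $e^{-i\gamma_jZ_uZ_v}$ to every edge and then $e^{-i\beta_jX_v}$ to every vertex. Finally it measures in the computational basis. Each output bit has a light cone of radius $p$, so the circuit defines a process on $\mathbb T$.

Let $c_{d,p}$ be the probability that this process cuts a given edge, maximized over the angles. The maximum is attained, by compactness. It equals the optimal expected cut fraction of QAOA on every $d$-regular graph of girth at least $2p+2$.

\begin{lemma}\label{lem:qaoa}
For any angles, the QAOA process is $2p$-dependent, has rank at most $4^p$, and has unbiased bits.
\end{lemma}

\begin{proof}
Sets at distance greater than $2p$ have disjoint light cones, and the input is a product state. Only $p$ gates cross a given edge, and each is a sum of two product operators. Expanding them in both the ket and the bra writes Eq.~\eqref{eq:form} as a sum of $4^p$ forms of rank one. Finally, the state is invariant under flipping all bits.
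\end{proof}

The same argument applies to qudits of dimension $q$ with a symmetric diagonal gate on the edges, and gives rank at most $q^{2p}$.

\section{Classical probabilistic circuits}\label{sec:paoa}

\subsection{Local rules}

Give each vertex an independent random seed. A \emph{local rule} computes the output at a vertex from the seeds within a fixed radius, in a way that commutes with automorphisms. Let $\F$ be the closure of the set of processes generated by local rules.

Applying a local rule with fresh seeds to a process in $\F$ gives a process in $\F$. The same holds for any finite-valued measurable function that commutes with automorphisms, since local functions approximate it in probability.

We need one known spectral bound~\cite{bghv}. For a function $f$ on directed edges, let $(Nf)_{u\to v}=\sum_{w\sim u,\,w\ne v}f_{w\to u}$. On $\ell^2$, the operator $N$ has spectral radius $\sqrt D$, and $\|N^\ell\|\ge D^{\ell/2}$. If $f$ is a bounded, centered, vector-valued equivariant function of a process in $\F$, then
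\begin{equation}\label{eq:spectral}
\E|(N^\ell f)_e|^2\le\|N^\ell\|^2\,\E|f_e|^2 .
\end{equation}
Indeed, for a local rule the covariance $\Sigma$ is a bounded positive invariant operator. The diagonal entry is a trace on invariant operators, and $\operatorname{tr}(N^\ell\Sigma N^{\ell*})\le\|N^\ell\|^2\operatorname{tr}\Sigma$. The inequality passes to limits.

\subsection{PAOA}\label{sec:circuit}

By a \emph{PAOA circuit} we mean a circuit of two-bit stochastic matrices acting on probabilistic bits (p-bits). We allow a constant number of auxiliary p-bits per vertex, much as Ref.~\cite{gpaoa} allows hidden spins. Each gate acts within a vertex or across an edge.

Any local rule can be approximated by one whose seeds consist of finitely many fair bits. Such a rule is a constant-depth PAOA circuit. Tossing a coin, $(a,b)\mapsto(a,a)$ and $(a,b)\mapsto(a,\neg(a\wedge b))$ are all two-bit stochastic matrices. With these gates each vertex draws its seed, collects the nearby seeds, and evaluates a fixed Boolean function. The parameters do not depend on the graph.

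Reference~\cite{weitz} uses one p-bit per vertex and treats SWAP gates as free. The auxiliary bits can be removed in that model, at the expense of depth. For a rule of radius $R$, color the $n$ vertices with $O(1)$ colors so that equal colors are more than $2R+1$ apart. Let vertices of equal color share a seed, which leaves the law at each edge unchanged. Reserve $O(1)$ p-bits for the seeds and for workspace, and compute the other outputs one at a time. This takes $O(n)$ gates and loses $O(1)$ cut edges.

\section{Performance guarantees}\label{sec:results}

\begin{theorem}\label{thm:main}
For every $d\ge3$ and $p\ge1$, there are $\delta>0$, a girth $g_0$, and a constant-depth PAOA circuit whose expected cut fraction is at least $c_{d,p}+\delta$ on every $d$-regular graph of girth at least $g_0$.
\end{theorem}

Since $p$ is arbitrary, for each $\varepsilon>0$ a single constant-depth circuit achieves $\sup_pc_{d,p}-\varepsilon$. The comparison also applies to random $d$-regular graphs. If $p\le c\log_Dn$ with $c<1/2$, almost all edges of such a graph have tree-like light cones. Hence a linear-time classical algorithm comes within $\varepsilon+o(1)$ of QAOA at all of these depths.

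The circuit in Theorem~\ref{thm:main} can be found by a finite search that does not involve the input graph. One enumerates finite rules, computes their cut probabilities exactly, and compares them with increasingly accurate upper bounds on $c_{d,p}$.

The theorem rests on a statement that does not mention Max-Cut.

\begin{theorem}\label{thm:general}
Every finitely dependent process of finite rank on $\mathbb T$ belongs to $\F$.
\end{theorem}

Thus classical local rules match QAOA to any accuracy for every objective that averages a local function, including Max-$k$-Cut.

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:general}]
Let $\mu$ be the optimal QAOA process and $k=2p$. By Lemma~\ref{lem:qaoa}, $\mu\in\F$. We show that a local rule strictly improves it.

Put $s_v=(-1)^{z_v+\operatorname{dist}(o,v)}$ for a root $o$, so that maximizing the cut means maximizing $\sum s_us_v$. Suppose that, almost surely, the configuration inside the sphere of radius $2k+2$ is optimal given its values on that sphere. Condition on boundary values of positive probability. The ball of radius $k+1$ still has law $\mu$, so each of its spins takes both values among the optimizers.

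Dynamic programming on the tree gives messages $h_{u\to v}=\operatorname{sgn}\sum_{w\sim u,\,w\ne v}h_{w\to u}\in\{0,\pm1\}$, starting from the boundary spins. A spin can take both values only if its incoming messages sum to zero. Within the smaller ball, this gives $h_{u\to v}=-h_{v\to u}$. An optimal pair $(s_u,s_v)$ therefore maximizes $s_us_v+h_{u\to v}(s_u-s_v)$, and $h_{u\to v}\ge0$ forces $s_u\ge s_v$.

Because the messages sum to zero, a path from $o$ along edges with $h\ge0$ can always be continued without backtracking. It reaches a vertex $v$ at distance $k+1$ with $s_o\ge s_v$ almost surely. This is impossible for independent unbiased spins.

So the ball is suboptimal with positive probability. Mark vertices independently with probability $1/2$. Around each mark with no other mark within distance $4k+5$, replace the interior of the ball by a uniformly random optimal configuration. The resulting process is in $\F$ and has cut probability greater than $c_{d,p}$. Some local rule with finite seeds therefore does too, and Sec.~\ref{sec:circuit} turns it into a circuit.
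\end{proof}

Theorem~\ref{thm:general} follows from Propositions~\ref{prop:markov} and~\ref{prop:hidden} below, because $\F$ is closed. Throughout, $C$ and $c$ denote positive constants that may change from line to line.

\section{From Markov fields to local rules}\label{sec:markov}

\subsection{Markov fields and reconstruction}

Give each vertex a state $\sigma=(z;a_1,\dots,a_d)$, consisting of a label and one state per port. Port states lie in a standard Borel space. Let $\pi$ be a law for $\sigma$ that is symmetric in the ports, with port marginal $\alpha$. Let $\kappa\ge0$ be a bounded symmetric kernel with $\int\kappa(a,a')\alpha(da')=1$. The \emph{Markov field} $M=(\pi,\kappa)$ has law
\begin{equation}
\prod_v\pi(d\sigma_v)\prod_{uv}\kappa(a_{uv},a_{vu})
\end{equation}
on each finite subtree, where $a_{uv}$ is the state of the port of $u$ facing $v$.

The half-tree across the edge of a port lies \emph{behind} that port. Let $y^{(n)}$ be the density, with respect to $\alpha$, of the port state given all states at depth at least $n$ behind it. This is a bounded reverse martingale. Write $|\cdot|$ for the $L^2(\alpha)$ norm and put $\chi_n=\E|y^{(n)}-1|^2$. The field is \emph{non-reconstructing} if $\chi_n\to0$. Equivalently, the port state is independent of the tail $\sigma$-field behind it.

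\begin{proposition}\label{prop:markov}
The labels of a non-reconstructing Markov field form a process in $\F$.
\end{proposition}

Conditional densities obey the belief propagation recursion
\begin{equation}\label{eq:bp}
y(a)\propto\int\kappa(a,a_d)\prod_{i<d}y_i(a_i)\prod_{i\le d}g(a_i)\,\pi(d\sigma),
\end{equation}
normalized to have mean one. For now $g=1$; later $g$ is an external field. On centered functions define
\begin{equation}
Kf(a)=\int\kappa(a,a')f(a')\,\alpha(da'),\qquad Jf(a)=\E_\pi[f(a_1)\mid a_2=a],\qquad B=KJ.
\end{equation}
Suppose $\kappa$ and the inputs $y_i=1+f_i$ lie between two positive constants. After $\ell$ iterations with $g=1$, the output is $1+F_\ell$, where
\begin{equation}\label{eq:expand}
F_\ell=\sum_{i=1}^{D^\ell}B^\ell f_i+O_\ell\Big(\sum_{i\ne j}|f_i||f_j|\Big).
\end{equation}
The overall normalizing factor is $Z=1+O_\ell(\sum_{i\ne j}|f_i||f_j|)$. Both statements follow by expanding $\prod_i(1+f_i)$ and applying Cauchy--Schwarz. The constants depend only on $d$, $\ell$ and the two bounds.

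For $0\le u<1$, let $M_u$ be the field with kernel $\kappa_u=1-u+u\kappa$. It is obtained by deleting each edge with probability $1-u$ and sampling the components independently from $M$. Deleting edges cannot help reconstruction, so $M_u$ is non-reconstructing whenever $M$ is. Its operator is $B_u=uB$.

\begin{lemma}\label{lem:finite}
If $M$ is non-reconstructing, the spectral radius of $B$ is at most $D^{-1/2}$. Moreover, the label process of $M$ is a limit of label processes of non-reconstructing fields with finitely many states.
\end{lemma}

\begin{proof}
The first claim is the Kesten--Stigum bound~\cite{ks}. The operator $B$ is compact. Suppose $Bf=\lambda f$ with $f\ne0$ and $D|\lambda|^2>1$. Sum $f$ over the outward ports at depth $n$ behind a port with state $a$, and divide by $(D\lambda)^n$. This gives a martingale with conditional mean $f(a)$. Its increments have variance $O((D|\lambda|^2)^{-n})$, so it converges in $L^2$ to a tail variable correlated with $f(a)$. This is a contradiction.

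For the second claim we use a contraction of the kind familiar from robust reconstruction~\cite{jm}. The joint law of the data behind the $D^\ell$ ports has density $Z$ with respect to the product of its marginals. Under that product the $f_i$ are independent and centered. Equation~\eqref{eq:expand} thus gives
\begin{equation}\label{eq:chi}
\chi_{n+\ell}=\E_{\rm prod}\big[Z|F_\ell|^2\big]\le2D^\ell\|B^\ell\|^2\chi_n+C_\ell\chi_n^{3/2}.
\end{equation}
Fix $u<1$. Average $\kappa_u$ over the cells of increasingly fine finite partitions that generate the port space. The averaged kernels obey the same bounds and converge to $\kappa_u$ in $L^2$. Hence their operators converge to $B_u$ in norm, and their fields converge to $M_u$ in total variation on finite subtrees. In particular, each $\chi_n$ converges.

Choose $\ell$ with $2D^\ell\|B_u^\ell\|^2<1/2$, and then $n$ with $C_\ell\chi_n^{1/2}<1/4$ for $M_u$. Both inequalities hold for a sufficiently fine partition, and Eq.~\eqref{eq:chi} then forces non-reconstruction. Recording only the cell of each port gives a finite field with the same labels. Finally let $u\to1$.
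\end{proof}

For the rest of this section the state space is finite, and we discard states of probability zero. We will follow $M_u$ from $u=0$, where the vertices are independent, towards $u=1$.

\subsection{Entropy of local rules}

Run a local rule on a random $d$-regular multigraph $G$ from the configuration model. Use a fixed output at the $o(n)$ vertices whose neighborhood is not a tree. Let $\nu$ be the process of the rule, and let $h=\liminf_nH(\sigma\mid G)/n$ be its Shannon entropy per vertex. Let $\mathcal K$ be the closure of the set of pairs $(\nu,h)$, for outputs in a given finite state space. This set is compact.

Write $\pi_\nu$, $\alpha_\nu$ and $\rho_\nu$ for the laws of a vertex state, a port state, and the two port states on an edge. Put
\begin{equation}
\mathcal B(\nu)=H(\pi_\nu)+\tfrac d2H(\rho_\nu)-dH(\alpha_\nu).
\end{equation}
The next lemma is a form of the standard counting bound~\cite{bowen,bbs}.

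\begin{lemma}\label{lem:entropy}
If $(\nu,h)\in\mathcal K$, then $h\le\mathcal B(\nu)$. If equality holds, $\nu$ is the Markov field with marginals $\pi_\nu$ and $\rho_\nu$.
\end{lemma}

\begin{proof}
The \emph{type} of $(G,\sigma)$ lists how often each vertex state and each pair of port states occurs. There are polynomially many types. By Stirling's formula, the number of pairs $(G,\sigma)$ of a given type, divided by the number of pairings $G$, is $\exp(n\mathcal B+O(\log n))$. Let $P_{\rm type}$ be the uniform law on those pairs. For a local rule the type concentrates, so
\begin{equation}
H(\sigma\mid G)=n\mathcal B(\nu)-\E\,\KL\big(\operatorname{law}(G,\sigma\mid{\rm type})\,\big\|\,P_{\rm type}\big)+o(n).
\end{equation}
Given $\sigma$, one samples $P_{\rm type}$ by uniformly permuting the ports in each state and pairing them according to a fixed template. Exploring a neighborhood shows that the local limit is the stated Markov field, which we call $M'$.

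A transposition changes the frequency of a local event $A$ by $O_A(1/n)$. By the bounded-differences inequality for permutations~\cite{mcd}, that frequency is sub-Gaussian with variance parameter $O_A(1/n)$. The variational formula for relative entropy now gives
\begin{equation}
|\nu(A)-M'(A)|^2\le C_A\,(\mathcal B(\nu)-h).
\end{equation}
The constant does not depend on the rule, so the inequality extends to $\mathcal K$.
\end{proof}

One consequence is that sparse sets in $\F$ nearly fall apart into finite pieces. The degree bound behind this is known~\cite{chv}.

\begin{lemma}\label{lem:sparse}
Let $S$ be a random vertex set with law in $\F$ and density $\delta$. One can invariantly delete $o(\delta)$ edges per vertex so that all components of $S$ become finite. The bound is uniform as $\delta\to0$.
\end{lemma}

\begin{proof}
The union $S'$ of the infinite components has law in $\F$. Let $\delta'\le\delta$ be its density and $\bar d$ its average induced degree. Let each port carry the membership bit of its vertex. Lemma~\ref{lem:entropy} gives
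\begin{equation}
0\le\mathcal B\le(1-\bar d/2)\,\delta'\log(1/\delta')+O(\delta'),
\end{equation}
so $\bar d\le2+o(1)$.

Within each component of $S'$, choose an invariant maximal set of centers at mutual distance greater than $2L$. Assign each vertex to its nearest center, breaking ties by random priorities of the centers. The cells are finite subtrees with at least $L$ vertices. They retain average degree at least $2-2/L$. Delete the edges between cells, and take $L$ large.
\end{proof}

\subsection{Stability of belief propagation}

Fix $u_0<1$. In this subsection $u$ is close to $u_0$, and the recursion~\eqref{eq:bp} and the operators $K$ and $B$ refer to $\kappa_u$. The field $g=1+\eta$ has $\alpha$-mean one and is close to $1$. Messages $y_e=1+f_e$ live on directed edges. They lie between $1-u$ and $\max\kappa$.

By Lemma~\ref{lem:finite}, we can fix $\ell$ such that, uniformly for $u$ near $u_0$,
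\begin{equation}\label{eq:ell}
D^{\ell/2}\|B^\ell\|\le\|N^\ell\|\,\|B^\ell\|\le\tfrac14 .
\end{equation}

\begin{lemma}\label{lem:tree}
Let $\Lambda$ be a finite subtree, and suppose Eq.~\eqref{eq:bp} holds on all directed edges inside $\Lambda$. With $C$ independent of $\Lambda$,
\begin{equation}
\sum_{e\ {\rm inside}\ \Lambda}|f_e|^2\le C\mathcal E,\qquad
\mathcal E=|\Lambda||\eta|^2+\sum_{e\ {\rm entering}\ \Lambda}|f_e|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\psi(x)=x/(\theta^2+x)$ and $\phi(f)=\psi(|f|^2)$, with $\theta$ small. Messages are bounded, so $\phi(f)$ is comparable to $|f|^2$. We claim that for some $\varrho<1$,
\begin{equation}\label{eq:phi}
\phi(F_\ell)\le\varrho\sum_i\phi(f_i).
\end{equation}
If the sum is at least one, this holds because $\phi$ is bounded away from one. Otherwise $|f_i||f_j|<\theta^2$ for all $i\ne j$. With $X=\sum_i|f_i|^2$, this implies $|f_i||f_j|\le\theta\sqrt X$. Equations~\eqref{eq:expand} and~\eqref{eq:ell} then give $|F_\ell|\le(1/4+C\theta)\sqrt X\le\sqrt X/2$. Since $X$ is bounded, $\psi(X/4)\le\varrho\psi(X)$. Subadditivity of $\psi$ proves the claim.

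Unroll the recursion $\ell$ steps from an edge $e$ inside $\Lambda$, stopping at entering edges. Replace $\eta$ and the entering $f$'s by zero. The recursion is Lipschitz, so $f_e=F_\ell+r_e$ with $\sum_e|r_e|^2\le C\mathcal E$. Here $F_\ell$ is evaluated on the $\ell$-step predecessors of $e$ that lie inside $\Lambda$, with all other inputs zero.

Root $\Lambda$ anywhere. The inside predecessors of an upward edge are upward, and each feeds at most one upward edge. Since $\sqrt\phi$ is Lipschitz, summing Eq.~\eqref{eq:phi} gives
\begin{equation}
\sum_{\rm up}\phi(f_e)\le\frac{1+\varrho}2\sum_{\rm up}\phi(f_e)+C\mathcal E .
\end{equation}
A downward edge has at most one downward $\ell$-step predecessor, and each downward edge feeds at most $D^\ell$ others. Equations~\eqref{eq:expand} and~\eqref{eq:ell} give
\begin{equation}
\sum_{\rm down}|f_e|^2\le\frac18\sum_{\rm down}|f_e|^2+C\sum_{\rm up}|f_e|^2+C\mathcal E .
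\end{equation}
The two bounds prove the lemma.
\end{proof}

Call $\nu$ \emph{$u$-stationary} if it is a Gibbs measure for the edge weights $\kappa_u$ and the vertex weights $\pi(\sigma)\prod_ig(a_i)$, where $g\propto\alpha/\alpha_\nu$. This choice of $g$ counteracts any drift of the port frequencies.

\begin{lemma}\label{lem:isolated}
If $(u,\nu)$ is sufficiently close to $(u_0,M_{u_0})$, and $\nu\in\F$ is $u$-stationary, then $\nu=M_u$.
\end{lemma}

\begin{proof}
\emph{Messages from infinity.} Let $y_e^{(n)}$ be the message computed from the states at depth $n$ behind a port of $v$. Condition on all states at depth at least $n$ behind that port, and on the other branches at $v$. The port state then has law proportional to $\alpha\,y^{(n)}_e\,r$. The factor $r$ does not depend on $n$ and lies between positive constants.

These conditional laws form a reverse martingale. Hence $y_e^{(n)}$ converges almost surely to some $y_e=1+f_e$, and conditional Jensen gives $\E|f_e|\le C\,\E|y_e^{(n)}-1|$. The limits satisfy Eq.~\eqref{eq:bp}. Given the tail, the law on a finite subtree is proportional to its Gibbs weights times the entering messages.

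Put $\varepsilon^2=\E|f_e|^2+|\eta|^2$. For fixed $n$, the quantity $\E|y_e^{(n)}-1|$ is continuous in $(u,\nu)$. Since $M_{u_0}$ is non-reconstructing, $\varepsilon\to0$ as $(u,\nu)\to(u_0,M_{u_0})$. It suffices to show that a sufficiently small $\varepsilon$ must be zero.

\emph{The mean is of second order.} Let $\bar f=\E f_e$ and $Y=\bar f+\eta$. Linearize Eq.~\eqref{eq:bp} and the tail-conditional law of a port, and average. This gives
\begin{equation}
\bar f=K(\eta+DJY)+O(\varepsilon^2),\qquad
\alpha_\nu/\alpha=1+(I+DJ)Y+O(\varepsilon^2).
\end{equation}
The definition of $g$ gives $\alpha_\nu/\alpha=1-\eta+O(\varepsilon^2)$. Eliminating $\bar f$ and $\eta$ yields $(2I+K+DJ)Y=O(\varepsilon^2)$.

Both $K$ and $J$ are self-adjoint, and $I+K\ge(1-u)I$. Also $I+DJ\ge0$, because its quadratic form at $f$ is $\operatorname{Var}_\pi(\sum_if(a_i))/d$. Therefore $Y$, $\bar f$ and $\eta$ are all $O(\varepsilon^2)$.

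\emph{Large messages carry a fixed share of the variance.} Apply Eq.~\eqref{eq:spectral} to $f-\bar f$. With Eqs.~\eqref{eq:expand} and~\eqref{eq:ell}, this gives
\begin{equation}
(\E|f_e|^2)^{1/2}\le\tfrac14(\E|f_e|^2)^{1/2}+C\varepsilon^2+C(\E|f_e|^4)^{1/2}.
\end{equation}
Thus $\varepsilon^2\le C\,\E|f_e|^4$ for small $\varepsilon$. For a sufficiently small constant $\vartheta>0$, it follows that
\begin{equation}\label{eq:large}
\E\big[|f_e|^2;\ |f_e|>\vartheta\big]\ge c\varepsilon^2 .
\end{equation}

\emph{Large messages cannot sustain themselves.} Let $A$ be the set of vertices that receive a message with $|f_e|>\vartheta$. Its density is at most $d\varepsilon^2/\vartheta^2$. Let $S_j$ be the $j$-neighborhood of $A$. The sets of edges entering $S_0,\dots,S_{L-1}$ are disjoint. For some $j<L$, the edges entering $S_j$ therefore contribute at most $d\varepsilon^2/L$ per vertex to $\sum_e|f_e|^2$.

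The set $S_j$ has law in $\F$ and density $O_L(\varepsilon^2)$. By Lemma~\ref{lem:sparse}, deleting $o_L(\varepsilon^2)$ edges per vertex splits it into finite subtrees. Apply Lemma~\ref{lem:tree} to each subtree, and average by the mass-transport principle. Using Eq.~\eqref{eq:large}, we obtain
\begin{equation}
c\varepsilon^2\le C\big(\varepsilon^2/L+o_L(\varepsilon^2)+\varepsilon^4\big),
\end{equation}
with $c$ and $C$ independent of $L$. Take $L$ large and then $\varepsilon$ small. This forces $\varepsilon=0$.
\end{proof}

\subsection{Interpolation}

\begin{proof}[Proof of Proposition~\ref{prop:markov}]
By Lemma~\ref{lem:finite}, we may assume finitely many states. For $(\nu,h)\in\mathcal K$ and $u<1$, define the free energy
\begin{align}
\Gamma_u(\nu,h)&=-h-\E_\nu\log\pi-\tfrac d2\E_\nu\log\kappa_u+d\,\KL(\alpha_\nu\|\alpha)\label{eq:gamma}\\
&=\big[\mathcal B(\nu)-h\big]+\KL(\pi_\nu\|\pi)+\tfrac d2\KL(\rho_\nu\|\kappa_u\,\alpha\otimes\alpha).
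\end{align}
By Lemma~\ref{lem:entropy}, $\Gamma_u\ge0$, and $\Gamma_u=0$ implies $\nu=M_u$. The minimum $\Gamma^*(u)$ over $\mathcal K$ is continuous in $u$. Independent sampling from $\pi$ shows that $\Gamma^*(0)=0$.

We first show that a minimizer $(\nu,h)$ with $\alpha_\nu>0$ is $u$-stationary. This adapts Holley's free-energy argument~\cite{holley,shriver}. Freeze $g=\alpha/\alpha_\nu$. For any other process $\nu'$,
\begin{equation}
\KL(\alpha_{\nu'}\|\alpha)=-\E_{\nu'}\log g+\KL(\alpha_{\nu'}\|\alpha_\nu).
\end{equation}
So $\Gamma_u$ is the ordinary free energy for the weights with field $g$, plus $d\,\KL(\alpha_{\nu'}\|\alpha_\nu)$.

Take local rules approaching $(\nu,h)$. Mark vertices with probability $\delta$. Resample each mark that has no marked neighbor from the Gibbs conditional law $\omega_v$ given its neighbors. For a fixed resampled set $U$, the ordinary free energy on $G$ drops by
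\begin{equation}
\E\,\KL\Big(\operatorname{law}(\sigma_U\mid\sigma_{U^c})\,\Big\|\prod_{v\in U}\omega_v\Big)
\ge\sum_{v\in U}\E\,\KL\big(\operatorname{law}(\sigma_v\mid\sigma_{U^c})\,\|\,\omega_v\big).
\end{equation}
Forgetting $U$ only increases the entropy.

Let $I_R$ be the expected divergence from $\omega_v$ of the $\nu$-conditional law of $\sigma_v$, given the rest of its radius-$R$ ball. By convexity, a mark that is alone in that ball contributes at least $I_R$ in the limit. The port law changes by $O(\delta)$. Hence $\Gamma_u$ drops by at least $\delta I_R-O_R(\delta^2)$. Minimality gives $I_R=0$ for every $R$. Since the weights are positive, $\nu$ is Gibbs.

Now suppose $\Gamma^*(u_0)=0$. By compactness, minimizers for $u$ near $u_0$ have $\nu$ near $M_{u_0}$. Lemma~\ref{lem:isolated} then gives $\nu=M_u$. Use such a minimizer as a trial point at a nearby $u'$. Equation~\eqref{eq:gamma} gives
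\begin{equation}
\Gamma^*(u')-\Gamma^*(u)\le\tfrac d2\E_{M_u}\log(\kappa_u/\kappa_{u'})\le C(u-u')^2 .
\end{equation}
This also holds with $u$ and $u'$ exchanged, so $\Gamma^*$ is constant near $u_0$. Its zero set is therefore nonempty, open and closed in $[0,1)$. Thus $M_u\in\F$ for all $u<1$, and $M\in\F$ by closure.
\end{proof}

\section{From QAOA to a hidden Markov field}\label{sec:hidden}

\begin{proposition}\label{prop:hidden}
Every $k$-dependent process $\mu$ of finite rank is a limit of label processes of non-reconstructing Markov fields.
\end{proposition}

The hidden states will be noisy messages, each summarizing a half-tree.

\subsection{Messages}

Let $V$ be the space of local functions on a half-tree, modulo the null space of Eq.~\eqref{eq:form}. It is finite-dimensional, and invariance makes the form symmetric. If $\dim V=1$, the labels are independent and there is nothing to prove.

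Write $\one$ for the class of the constant function, and call $\langle w,\one\rangle$ the \emph{mass} of $w$. Let $\Omega_0$ be the closure of the classes of nonnegative functions of mass one. This convex set is compact, since $\langle w,f\rangle$ is bounded on it for each local $f$. The form is nonnegative on $\Omega_0\times\Omega_0$. Adding small centered functions to $\one$ shows that $\one$ is an interior point of $\Omega_0$ within the mass-one hyperplane. From here on, $|\cdot|$ is a Euclidean norm on $V$.

For each label $z$ of positive probability, let $T_z(w_1,\dots,w_D)$ be the class of the indicator that the root has label $z$, multiplied by the functions $w_i$ on its $D$ branches. This is a well-defined multilinear map. Its values, over all $z$, span $V$. The form
\begin{equation}
S_z(w_1,\dots,w_d)=\langle T_z(w_1,\dots,w_D),w_d\rangle
\end{equation}
is symmetric, and $\sum_zT_z(\one,\dots,\one)=\one$.

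Let $\dep_tw=(1-t)w+t\langle w,\one\rangle\one$. Inserting this map on an edge corresponds to deleting the edge with probability $t$ and sampling the two sides independently.

Fix a small $s>0$ and put $\Omega=\dep_s\Omega_0$. On inputs from $\Omega$, the mass of $T_z$ is at least $s^D\mu(z)>0$. Choose a probability density $\zeta$ on $\Omega$ that has mean $\one$ and lies between positive constants. Such a density exists because $\one$ is an interior point.

\subsection{A stable fixed point}

All message laws below have mean $\one$. Write $Q\preceq Q'$ if $\int\phi\,dQ\le\int\phi\,dQ'$ for every continuous convex $\phi$. Monotone sequences in this order converge weakly. Two ordered laws with equal variance coincide.

For a law $Q$ on $\Omega$, let $\mathcal PQ$ be the law of $T_z(w_1,\dots,w_D)$ normalized to mass one, where $(z,w_1,\dots,w_D)$ has weight $\langle T_z(w_1,\dots,w_D),\one\rangle\prod_iQ(dw_i)$. The map $\mathcal P$ preserves the mean. It also preserves $\preceq$, because the perspective $\langle w,\one\rangle\,\phi(w/\langle w,\one\rangle)$ of a convex function is convex.

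For $s<t<2s$, define
\begin{equation}
\Psi_tQ=s\zeta+(1-s)\dep_t\mathcal PQ,\qquad Q_t=\lim_n\Psi_t^n\delta_\one ,
\end{equation}
where $\dep_t$ acts on a law by push-forward. The limit is increasing and is a fixed point of $\Psi_t$. By Jensen's inequality, $Q_t$ decreases with $t$. Such monotonicity is standard in the density evolution of error-correcting codes~\cite{ru}.

The variance $v(t)=\int|w-\one|^2dQ_t$ is therefore monotone. Fix a point $t$ at which it is differentiable. For small $\tau>0$, define $t'$ by $1-t'=(1-\tau)(1-t)$. Then $Q_{t'}\to Q_t$ as $\tau\to0$. Also put $R=\dep_t\mathcal PQ_t$. Since $Q_t$ has full support in $\Omega$, the support of $R$ spans $V$. Hence $R$ has nonsingular covariance on the hyperplane.

A \emph{path environment} $x$ of length $\ell$ consists of a label and $d-2$ side messages at each of $\ell$ vertices. Composing the maps $\dep_tT_z(\,\cdot\,,\text{side messages})$ gives a linear map $A_x$. Put
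\begin{equation}
Z_x(w)=\langle A_xw,\one\rangle,\qquad\Phi_x(w)=A_xw/Z_x(w).
\end{equation}
The symbol $\int dx$ sums over the labels and integrates the side messages against $Q_t$.

\begin{lemma}\label{lem:stable}
For some $\ell$,
\begin{equation}\label{eq:stable}
[(1-s)D]^\ell\int\Big(\sup_\Omega Z_x\Big)\operatorname{Lip}_\Omega(\Phi_x)^2\,dx<\frac12 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the map
\begin{equation}
\Psi^{(\tau)}Q=s\zeta+(1-s)\big[(1-\tau)\dep_t\mathcal PQ+\tau\delta_\one\big].
\end{equation}
By Jensen's inequality, $\Psi^{(\tau)}Q\succeq\Psi_{t'}Q$. Hence $n$ iterations of $\Psi^{(\tau)}$ starting from $Q_t$ give a law of variance at least $v(t')$. At $\tau=0$, that variance equals $v(t)$.

Differentiate at $\tau=0$. The map $\mathcal P$ is multilinear in its $D$ input laws. The derivative is therefore a sum over the place where one message of law $R$ is replaced by $\one$. A replacement at depth $\ell$ can occur at $D^\ell$ places, and survives with probability $(1-s)^\ell$. Both $Z_x$ and $Z_x\Phi_x$ are linear and $R$ has mean $\one$, so the loss of variance takes the form
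\begin{equation}\label{eq:sumrule}
(1-s)\sum_{\ell<n}[(1-s)D]^\ell\int\E_{w\sim R}\big[Z_x(w)\,|\Phi_x(w)-\Phi_x(\one)|^2\big]dx\le|v'(t)| .
\end{equation}
This holds for every $n$, so the terms of the series tend to zero.

It remains to compare them with Eq.~\eqref{eq:stable}. The linear function $Z_x$ is nonnegative on $\Omega_0$, which contains a ball around $\one$. Its Lipschitz constant on the hyperplane is thus at most $CZ_x(\one)$. On $\Omega$ we have $sZ_x(\one)\le Z_x\le CZ_x(\one)$. These constants do not depend on $x$ or $\ell$.

Let $L_xw=A_xw-Z_x(w)\Phi_x(\one)$. Then $L_x\one=0$ and $\Phi_x(w)-\Phi_x(\one)=L_xw/Z_x(w)$. Using the nonsingular covariance of $R$,
\begin{equation}
\Big(\sup_\Omega Z_x\Big)\operatorname{Lip}_\Omega(\Phi_x)^2\le\frac{C\|L_x\|^2}{Z_x(\one)}\le C\,\E_{w\sim R}\frac{|L_xw|^2}{Z_x(w)} .
\end{equation}
The last expectation is the integrand in Eq.~\eqref{eq:sumrule}.
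\end{proof}

\subsection{The hidden field}

We now add smooth noise to the messages. Let $\xi$ be a mass-zero vector with density $\varphi_0(\xi)\propto(1-|\xi|^2)_+^2$. Rescale the norm so that the support of $\xi$ is small. We can then ensure that $\one+\xi\in\Omega$ and $\operatorname{law}(\one+\xi)\preceq R$. For the latter, let $\Sigma$ be the covariance of $R$. Given $\xi$, sample $w$ with density $1+\xi\cdot\Sigma^{-1}(w-\one)$ relative to $R$. This $w$ has conditional mean $\one+\xi$ and marginal law $R$.

For $m\in\Omega_0$, let $\varphi(w|m)$ be the density of
\begin{equation}
w=\dep_{t'}m+\tau\xi=(1-\tau)\dep_tm+\tau(\one+\xi)\in\Omega .
\end{equation}
Define $\widetilde\Psi Q=s\zeta+(1-s)\int\varphi(\cdot|m)\,\mathcal PQ(dm)$. This map preserves $\preceq$. Convexity gives $\widetilde\Psi Q\succeq\Psi_{t'}Q$ and $\widetilde\Psi Q_t\preceq Q_t$. Hence the fixed point $\widetilde Q=\lim_n\widetilde\Psi^n\delta_\one$ satisfies
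\begin{equation}
Q_{t'}\preceq\widetilde Q\preceq Q_t .
\end{equation}
In particular, $\widetilde Q\to Q_t$ as $\tau\to0$. The density $q$ of $\widetilde Q$ lies between positive constants on $\Omega$.

Let $\pi$ give $(z;w_1,\dots,w_d)$ the density $S_z(w_1,\dots,w_d)\prod_iq(w_i)$. The state of port $i$ is $a_i=(w_i,m_i)$. Here $w_i$ is the incoming message, and the outgoing message $m_i$ is $T_z((w_j)_{j\ne i})$ normalized to mass one. The port law is $\alpha(dw,dm)=\langle w,m\rangle\,\widetilde Q(dw)\,\mathcal P\widetilde Q(dm)$. Set
\begin{equation}\label{eq:kappa}
\kappa(a,a')=\frac1{q(w)q(w')}\left[s\,\zeta(w)\zeta(w')+(1-s)\frac{\varphi(w|m')\,\varphi(w'|m)}{\langle m,\dep_{t'}m'\rangle}\right].
\end{equation}
This kernel is symmetric. It is bounded because $\langle m,\dep_{t'}m'\rangle\ge s$. To check its normalization, integrate against $\alpha(da')$, first over $w'$. Since $\int\langle w',m'\rangle\varphi(w'|m)\,dw'=\langle m,\dep_{t'}m'\rangle$, the denominator cancels. The fixed-point equation for $q$ then gives one.

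Thus $(\pi,\kappa)$ is a Markov field. We mark each edge as \emph{erased} or \emph{intact}, according to which term of Eq.~\eqref{eq:kappa} it uses.

The field has a simple description once a root is chosen. Consider a child with upward output $m$, whose parent has downward output $m'$. Let $w^\uparrow$ and $w^\downarrow$ be the messages received by the parent and the child. The factor $S_z$ of the child equals the mass of its upward $T_z$ times $\langle m,w^\downarrow\rangle$. Combine this last factor with the edge weight. The result is $s\zeta(w^\uparrow)$ or $(1-s)\varphi(w^\uparrow|m)$, multiplied by the following probability density for $w^\downarrow$:
\begin{equation}\label{eq:down}
\zeta(w^\downarrow)\langle m,w^\downarrow\rangle\quad\text{(erased)},\qquad
\frac{\varphi(w^\downarrow|m')\langle m,w^\downarrow\rangle}{\langle m,\dep_{t'}m'\rangle}\quad\text{(intact)}.
\end{equation}
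Call the labels, edge marks and upward messages the \emph{upward data}. Given these, the downward messages form a Markov chain with transitions~\eqref{eq:down}.

Integrate out the downward messages. The masses telescope, so the upward data are weighted by the multilinear contraction of the maps $T_z$. In this contraction an erased edge acts as $w\mapsto\langle w,\one\rangle w^\uparrow$, with $w^\uparrow\sim\zeta$. An intact edge acts as $w\mapsto\dep_{t'}w+\tau\langle w,\one\rangle\xi$, with $\xi\sim\varphi_0$.

On average each edge acts as $\dep_{\bar t}$, where $1-\bar t=(1-s)(1-t')$, and each boundary message averages to $\one$. The labels are therefore obtained by deleting edges with probability $\bar t$ and sampling the components independently from $\mu$. For $\tau\le s$ we have $\bar t\le4s$. So the label process tends to $\mu$ as $s\to0$.

\subsection{Non-reconstruction}

To finish the proof of Proposition~\ref{prop:hidden}, we show that the field is non-reconstructing for small $\tau$. Consider a half-tree whose root has external port state $(w,m)$. By the Markov property, it suffices to show that $(w,m)$ is independent of the tail of this half-tree. Let $\mathcal U_r$ denote the upward data at levels $r$ and below, where the root is at level zero.

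\emph{The upward message forgets the tail.} Let $X_r$ consist of the labels in the top $r$ levels, together with the marks and noise variables on the edges between them. Let $m^{(r)}$ be the root output computed from $X_r$, with all messages from below replaced by $\one$.

By multilinearity, $\E[m\mid X_r]=m^{(r)}$. The law of $m^{(r)}$ is $\mathcal P\widetilde\Psi^{r-1}\delta_\one$, which converges to the law of $m$. The variances converge, so $m^{(r)}\to m$ in $L^2$.

Moreover, $X_r$ is independent of $\mathcal U_{r+k}$. To see this, integrate out the variables between them. The vector entering the top levels along each edge is then the class of a function of labels at levels $r+k$ and below. By $k$-dependence, this class is a multiple of $\one$, so the joint density factorizes. Consequently, $m$ is independent of the $\sigma$-field $\bigcap_r\sigma(\mathcal U_r)$.

\emph{The downward messages forget their start.} Fix $r$. Alongside the true downward chain, run a second chain with the same upward data, started from $\one$ at level $r$. Its law depends only on $\mathcal U_r$. On erased edges, give both chains the same message.

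On an intact edge, Eq.~\eqref{eq:down} gives the noise $\xi$ the density $(1+\theta\cdot\xi)\varphi_0(\xi)$. The vector $\theta$ is $O(\tau)$ and is $O(\tau)$-Lipschitz in the parent's output. We have
\begin{equation}
\xi\varphi_0=-\tfrac16\nabla\big[(1-|\xi|^2)\varphi_0\big].
\end{equation}
As $\theta$ varies, this density is therefore transported by the velocity field $\dot\theta\,(1-|\xi|^2)/[6(1+\theta\cdot\xi)]$. We can thus couple the two noises so that $|\xi-\tilde\xi|\le C|\theta-\tilde\theta|$. Do this independently on all edges.

Follow one downward path through a block of $\ell$ steps, with $\ell$ from Lemma~\ref{lem:stable} and environment $x$. If any edge is erased, the chains merge. Otherwise their distance is multiplied by at most $\operatorname{Lip}_\Omega(\Phi_x)+C_\ell\tau$. Indeed, with common noise the block map is within $O_\ell(\tau)$ of $\Phi_x$ in $C^1(\Omega)$. The difference between the noises adds only $O_\ell(\tau^2)$ times the initial distance.

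To average this bound, root the field at the far end of the path. The true messages along the path then form a Markov chain. Given its past and its current value $w_0$, the next block is intact with environment $x$ with weight at most $(1-s)^\ell(Z_x(w_0)+C_\ell\tau)$. The side messages are now integrated against $\widetilde Q$.

The integrand in Eq.~\eqref{eq:stable} is continuous in the side messages, and $\widetilde Q\to Q_t$. For small $\tau$, each block therefore multiplies the expected squared distance by at most $D^{-\ell}/2$. Summing over all vertices at level $r+j\ell$ gives
\begin{equation}\label{eq:contract}
\E\sum_v|w_v^\downarrow-\tilde w_v^\downarrow|^2\le CD^r2^{-j}.
\end{equation}

The square root of the density~\eqref{eq:down} is Lipschitz in the parent's incoming message, with a constant depending on $\tau$. Squared Hellinger distance is subadditive over independent coordinates. By Eq.~\eqref{eq:contract}, we can therefore couple the next level so that \emph{all} its messages agree, with probability tending to one as $j\to\infty$. After that the chains can be kept equal.

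\emph{Conclusion.} Let $A$ be a tail event. The coupling shows that its probability, given $w$ and all the upward data, equals its conditional probability under the second chain. This probability is $\mathcal U_r$-measurable for every $r$, so it is independent of $m$. Given the upward data, $w$ has density $q(w)\langle m,w\rangle$, which depends only on $m$. Hence $A$ is independent of $(w,m)$. This proves Proposition~\ref{prop:hidden}, and with it Theorems~\ref{thm:general} and~\ref{thm:main}. \qed

\section{Conclusion}\label{sec:conclusion}

We have shown that constant-depth circuits of two-bit stochastic gates outperform QAOA on high-girth regular graphs, at every degree $d\ge3$ and every depth. On these graphs, no choice of depth or angles lets QAOA pass the best cut fraction available to classical local algorithms. Three caveats apply.

First, the proof gives no useful bound on the classical radius, the required girth, or the margin $\delta$. It does not claim that a classical rule of radius $p$ matches depth-$p$ QAOA. The equal-radius comparisons of Refs.~\cite{morone,senge,ring} address that separate question, which remains open for general $d$ and $p$.

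Second, our circuits use the gate set of Ref.~\cite{weitz}, but not its particular one-layer ans\"atze. We make no claim about how easily they can be trained.

Third, we approximate local statistics on regular, locally tree-like graphs. The result does not cover sampling the full output distribution, graphs with many short cycles, or depths at which the light cones contain cycles.

It would be interesting to extend the argument to sparse Erd\H{o}s--R\'enyi graphs. One may also ask whether the rank condition can be dropped, and whether the limit in Theorem~\ref{thm:general} can be replaced by an exact factor. Both steps together would answer Lyons's question in full.

\begin{thebibliography}{99}
\bibitem{fgg} E. Farhi, J. Goldstone, and S. Gutmann, A quantum approximate optimization algorithm, arXiv:1411.4028.
\bibitem{weitz} G. Weitz, L. Pira, C. Ferrie, and J. Combes, Sub-universal variational circuits for combinatorial optimization problems, arXiv:2308.14981.
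\bibitem{gpaoa} A. S. Abdelrahman, S. Chowdhury, F. Morone, and K. Y. Camsari, Generalized probabilistic approximate optimization algorithm, arXiv:2507.07420.
\bibitem{hastings} M. B. Hastings, Classical and quantum bounded depth approximation algorithms, arXiv:1905.07047.
\bibitem{marwaha} K. Marwaha, Local classical MAX-CUT algorithm outperforms $p=2$ QAOA on high-girth regular graphs, Quantum \textbf{5}, 437 (2021).
\bibitem{basso} J. Basso, E. Farhi, K. Marwaha, B. Villalonga, and L. Zhou, The quantum approximate optimization algorithm at high depth for MaxCut on large-girth regular graphs and the Sherrington--Kirkpatrick model, arXiv:2110.14206.
\bibitem{fgrv} E. Farhi, S. Gutmann, D. Ranard, and B. Villalonga, Lower bounding the MaxCut of high girth 3-regular graphs using the QAOA, arXiv:2503.12789.
\bibitem{apte} A. Apte, A. Khan, E. Farhi, K. Marwaha, S. Boulebnane, and R. Shaydulin, Provable classical and quantum local algorithms for Max-$k$-Cut and quantum advantage at moderate girth, arXiv:2609.39042.
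\bibitem{morone} F. Morone, S. Rawat, and D. Sels, Whither quantum advantage? New classical lower bounds for Max-Cut on large-girth 3-regular graphs, arXiv:2610.17236.
\bibitem{senge} S. Senge, LAIF: Autoresearch for the rest of us, arXiv:2612.01141, Sec.~10.3.1.
\bibitem{ring} V. Vijendran, D. E. Koh, and S. M. Assad, Classical local algorithms beat QAOA on the ring of disagrees, arXiv:2612.06404.
\bibitem{ams} A. El Alaoui, A. Montanari, and M. Sellke, Local algorithms for maximum cut and minimum bisection on locally treelike regular graphs of large degree, Random Struct. Algorithms \textbf{63}, 689 (2023).
\bibitem{fullsupport} OpenAI, Full support of the zero-temperature Sherrington--Kirkpatrick order parameter, preprint, github.com/openai/math (2026).
\bibitem{chm} A. Chen, N. Huang, and K. Marwaha, Local algorithms and the failure of log-depth quantum advantage on sparse random CSPs, arXiv:2310.01563.
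\bibitem{lyons} R. Lyons, Factors of IID on trees, Combin. Probab. Comput. \textbf{26}, 285 (2017).
\bibitem{nsz} D. Nam, A. Sly, and L. Zhang, Ising model on trees and factors of IID, Commun. Math. Phys. \textbf{389}, 1009 (2022).
\bibitem{ising} OpenAI, The sharp factor-of-IID threshold for the free Ising model on regular trees, preprint, github.com/openai/math (2026).
\bibitem{gpy} R. Gheissari, W. Perkins, and C. Yap, Fixed-magnetization Ising on random graphs up to reconstruction, arXiv:2511.16620.
\bibitem{bghv} \'A. Backhausz, B. Gerencs\'er, V. Harangi, and M. Vizer, Correlation bounds for distant parts of factor of IID processes, Combin. Probab. Comput. \textbf{27}, 1 (2018).
\bibitem{ks} H. Kesten and B. P. Stigum, Additional limit theorems for indecomposable multidimensional Galton--Watson processes, Ann. Math. Statist. \textbf{37}, 1463 (1966).
\bibitem{jm} S. Janson and E. Mossel, Robust reconstruction on trees is determined by the second eigenvalue, Ann. Probab. \textbf{32}, 2630 (2004).
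\bibitem{bowen} L. Bowen, The ergodic theory of free group actions: entropy and the $f$-invariant, Groups Geom. Dyn. \textbf{4}, 419 (2010).
\bibitem{bbs} \'A. Backhausz, C. Bordenave, and B. Szegedy, Typicality and entropy of processes on infinite trees, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{58}, 1959 (2022).
\bibitem{mcd} C. McDiarmid, On the method of bounded differences, in \emph{Surveys in Combinatorics} (Cambridge University Press, 1989).
\bibitem{chv} E. Cs\'oka, V. Harangi, and B. Vir\'ag, Entropy and expansion, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{56}, 2428 (2020).
\bibitem{holley} R. Holley, Free energy in a Markovian model of a lattice spin system, Commun. Math. Phys. \textbf{23}, 87 (1971).
\bibitem{shriver} C. Shriver, Free energy, Gibbs measures, and Glauber dynamics for nearest-neighbor interactions on trees, arXiv:2011.00653.
\bibitem{ru} T. Richardson and R. Urbanke, \emph{Modern Coding Theory} (Cambridge University Press, 2008).
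\end{thebibliography}

\end{document}
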